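\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\loc}{\operatorname{loc}}

\title[On the Hasse norm principle]{On the Hasse norm principle for varieties
over finitely generated fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a non-real function field in $m$ variables over a number field $k$,
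and $Z$ a proper $F$-scheme. We compare the quotient of $K^M_{m+1}(F)$ by the
norms from the closed points of $Z$ with its analogues at the places of $k$.
The defect is controlled by the cohomology of Berkovich spaces over the
trivially valued field $k$. We deduce that the Hasse norm principle of Kato and
Saito, which is the case $m=0$, holds for all $m$ for rationally connected
varieties, for arbitrary hypersurfaces of degree at most $N$ in $\mathbb P^N$,
and for geometrically integral varieties defined over $k$. For every $m\geq1$
it fails for a torsor under an abelian surface.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a number field and $F$ a finitely generated extension of
transcendence degree $m$ in which $k$ is algebraically closed. We assume
throughout that $F$ is non-real, and put $q=m+1$. For a place $v$ of $k$, let
$k_v$ be the algebraic closure of $k$ in its completion at $v$, and
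$F_v=F\otimes_kk_v$. For a non-empty proper $F$-scheme $Z$ and an extension $L/F$
we set
$$Q(Z/L)=\operatorname{coker}\Big(\bigoplus_{z\in Z_L\ \mathrm{closed}}
K^M_q(\kappa(z))\xrightarrow{\ N\ }K^M_q(L)\Big).$$
The Hasse norm principle for $Z$ is the injectivity of
\begin{equation}\label{loc}
\loc\colon Q(Z/F)\longrightarrow\prod_vQ(Z/F_v).
\end{equation}
If $m=0$ and $Z$ is the spectrum of a Galois extension, then the principle holds
in the cyclic case by Hasse's theorem, and Tate \cite[\S11.4]{Tate} determined the
kernel in general. Kato and Saito \cite[Thm.\ 4]{KS} proved that for $m=0$ and $Z$
smooth and geometrically connected, $\loc$ is an isomorphism onto the direct sum.
This is the global input to Wittenberg's proof \cite{Wit} that totally imaginary
number fields have the property $C_1^1$ of Kato and Kuzumaki \cite{KK}. For
$m\geq 1$, Kato \cite{Kato} (for $m=1$) and Jannsen \cite{Jan} proved a Hasse
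principle for $H^{m+2}(F,\Z/n(m+1))$, which gives the injectivity of \eqref{loc}
when $Z$ is, for instance, the spectrum of a quadratic extension. Norm groups of
hypersurfaces over function fields of curves over local and higher local fields
were studied by Izquierdo and Lucchini Arteche \cite{ILA} and by Gambardella
\cite{Gam}.

We address the question whether the theorem of Kato and Saito extends to
$m\geq1$. It does not extend to all geometrically integral varieties, but the
obstruction is topological, and it vanishes for rationally connected ones.

To state the results, fix a multiple $n$ of the degree of some closed point of $Z$,
so that $n$ kills all the groups $Q(Z/L)$. Put $\Lambda=\Z/n$ and
$A^\vee=\Hom(A,\Lambda)$. Choose a smooth projective model $X/k$ of $F$ and a
proper morphism $\cZ\to X$ with generic fiber $Z$. Let $Z_\bullet$ and $\cZ_\bullet$
be the \v Cech nerves of $Z/F$ and $\cZ/X$. We write $(-)^{\an}$ for the topological
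space underlying the Berkovich analytification over $k$ \emph{with the trivial
absolute value}, and define
$$D_i(Z)=\varinjlim_{U}\,H^{m+i}_c(\cZ^{\an}_{U,\bullet},\Lambda)^\vee,$$
where $U$ runs over the dense open subsets of $X$. The Kato homology groups $KH_i$
below are recalled in Section \ref{review}.

\begin{thm}[Thm.\ \ref{sequence}]\label{introA}
The map $\loc$ has image in the direct sum, and there is an exact sequence
$$\bigoplus_vKH_2(Z_\bullet/F_v)\to D_2(Z)\to Q(Z/F)\xrightarrow{\loc}
\bigoplus_vQ(Z/F_v)\to D_1(Z)\to0.$$
\end{thm}

If $m=0$ and $Z$ is the spectrum of a Galois extension with group $G$, then
$D_i(Z)=H_i(G,\Lambda)$, and this is a form of Tate's theorem. Our main result is
the following.

\begin{thm}[Thm.\ \ref{HNP}]\label{introB}
The map
$$\loc\colon Q(Z/F)\longrightarrow\bigoplus_vQ(Z/F_v)$$
is an isomorphism in each of the following cases:
\begin{enumerate}
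\item $Z$ is smooth and rationally connected;
\item $Z\subset\mathbb P^N_F$ is defined by forms of degrees $d_1,\dots,d_r\geq1$
with $\sum d_i\leq N$;
\item $Z=Z_0\times_kF$ with $Z_0$ geometrically integral over $k$.
\end{enumerate}
\end{thm}

Rationally connected varieties are understood to be geometrically integral. No
smoothness or reducedness is required in (2). For $m=0$, case (3) is the theorem of
Kato and Saito over totally imaginary fields.

\begin{cor}[Cor.\ \ref{surj}]
If $Z$ is as in Theorem \ref{introB} and has a zero-cycle of degree one over $F_v$
for every finite place $v$, then $K^M_{m+1}(F)$ is generated by the norms from the
closed points of $Z$.
\end{cor}

Case (2) also reduces the property $C_1^{m+1}$ for $F$, which is predicted by Kato
and Kuzumaki, to the same property for the fields $F_v$. We do not compute the local
groups, so we do not prove their conjecture.

In the last section we consider function fields of curves, and we show that Theorem
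\ref{introB} needs a hypothesis beyond geometric integrality.

\begin{thm}[Thms.\ \ref{curves} and \ref{counter}]
If $m=1$ and $Z$ is smooth and geometrically connected, then
$Q(Z/F)\to\bigoplus_vQ(Z/F_v)$ has finite kernel and cokernel. For every $m\geq1$
there is a torsor $Z$ under an abelian surface over $\Q(\sqrt{-1})(t_1,\dots,t_m)$
for which this map is not injective.
\end{thm}

The proofs identify $Q(Z/F)$ with the first Kato homology group of $Z_\bullet$, and
then dualize the local-global defect of Kato homology. The arithmetic input is
Jannsen's theorem \cite{Jan}. The idea that this defect is a weight homology theory
is also his, and the relation between weight zero cohomology and analytic spaces is
due to Berkovich \cite{Ber2}. The geometric input is the theorem of Hogadi and Xu
\cite{HX} on degenerations of rationally connected varieties, which extends work of
Koll\'ar \cite{KolAx}. Related results over Laurent series fields are due to Brown and
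Foster \cite{BF} for Berkovich spaces and to Tian \cite{Tian} for Kato homology.

\section{Review of Kato homology and Berkovich spaces}\label{review}

\subsection{Kato complexes}
Let $L$ be a field of characteristic zero, $Y$ a scheme of finite type over $L$, and
$s\geq0$. The Kato complex $C^s(Y/L)$ of \cite{Kato} has in homological degree $a$ the
term
$$\bigoplus_{y\in Y_{(a)}}H^{a+s+1}(\kappa(y),\Lambda(a+s)),$$
where $Y_{(a)}$ is the set of points of dimension $a$. It is the cycle complex of a
cycle module \cite{Rost}. Hence it is covariant for proper maps, compatibly with
algebraic extension of $L$, and for $T\subset Y$ closed we have
\begin{equation}\label{localization}
C^s(Y/L)/C^s(T/L)=C^s((Y\setminus T)/L).
\end{equation}
For a simplicial proper scheme we take the total complex. For $L/F$ algebraic, we
denote the homology of $C^q(Z_{L,\bullet}/L)$ by $KH_i(Z_\bullet/L)$.

For $Y$ of finite type over $k$, restriction maps $C^1(Y/k)$ into the direct sum of
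the complexes $C^1(Y_{k_v}/k_v)$ by \cite[Prop.\ 1.2, Rem.\ 1.4]{Jan}. We put
$$W(Y)=\cone\Big(C^1(Y/k)\to\bigoplus_vC^1(Y_{k_v}/k_v)\Big).$$
This complex is concentrated in homological degrees $\geq0$.

\begin{thm}[Jannsen]\label{jannsen}
1) The restriction map
$$H^{q+1}(F,\Lambda(q))\to\bigoplus_vH^{q+1}(F_v,\Lambda(q))$$
is injective.

2) If $Y$ is smooth, projective and connected over $k$, then $H_0(W(Y))\cong\Lambda$
and $H_a(W(Y))=0$ for $a>0$.
\end{thm}

With completions in place of the fields $k_v$, these are \cite[Thms.\ 0.1, 0.5]{Jan}.
This implies 1) at once. It implies 2) because the homology of the Kato complex is
unchanged by the extension from $k_v$ to its completion \cite[Thm.\ 0.3]{JanRig}.

\subsection{Duality with Berkovich cohomology}
If $Y$ is proper over $k$, then $Y^{\an}$ is a compact Hausdorff space with the same
connected components as $Y$ \cite[\S3.5]{Ber}. If $Y$ is moreover smooth and
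connected, then $Y^{\an}$ is contractible; this is the case of an empty boundary in
\cite[Thm.\ 3.26]{Thu}. Cohomology of topological spaces is sheaf cohomology, and
$\mathbf D(\Lambda)$ is the derived $\infty$-category of $\Lambda$-modules.

\begin{prop}\label{duality}
There is an equivalence
$$W(Y)^\vee\simeq R\Gamma(Y^{\an},\Lambda)$$
of $\mathbf D(\Lambda)$-valued presheaves on the category of proper $k$-schemes. The
cohomology groups of these complexes are finite.
\end{prop}

\begin{proof}
Let $\mathcal F$ be either of the two presheaves. It has values in
$\mathbf D^{\geq0}(\Lambda)$ and vanishes on the empty scheme. It sends abstract
blow-up squares to cartesian squares. For $W^\vee$ this follows from
\eqref{localization}. For the second presheaf it follows because the cohomology of
the pair $(Y^{\an},T^{\an})$ is the compactly supported cohomology of
$(Y\setminus T)^{\an}$. By Voevodsky's theorem on cd-structures (\cite{Voe1},
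\cite[Thm.\ 3.2.5]{AHW}), $\mathcal F$ is therefore a sheaf for the topology
generated by these squares.

There is a natural map $\Lambda^{\pi_0(Y)}\to\mathcal F(Y)$. For the second presheaf
it is the inclusion of $H^0$. For the first it is dual to the map given on each
connected component by the push-forward to $W(\Spec k)$, followed by the sum of the
local invariants $W(\Spec k)\to\Lambda$. If $Y$ is connected, the resulting map
$H_0(W(Y))\to\Lambda$ is onto, because corestriction preserves the invariants of
Brauer classes over local fields. Hence $\Lambda^{\pi_0(Y)}\to\mathcal F(Y)$ is an
equivalence for $Y$ smooth and projective, by Theorem \ref{jannsen} in the first case
and by contractibility in the second.

By Chow's lemma and resolution of singularities, every proper $k$-scheme is covered
by smooth projective ones. So $\Lambda^{\pi_0}\to\mathcal F$ induces isomorphisms on
cohomology sheaves. Both sides lie in $\mathbf D^{\geq0}$, hence this map exhibits
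$\mathcal F$ as the sheafification of $\Lambda^{\pi_0}$. This gives the equivalence.
Finiteness follows from the smooth projective case by induction on the dimension,
using abstract blow-up squares.
\end{proof}

\section{The local-global sequence}

\subsection{Norm groups as Kato homology}
The field $F(\sqrt{-1})$ has cohomological dimension at most $m+2$. Since $F$ is
non-real, its absolute Galois group is torsion free, so that $\mathrm{cd}(F)\leq
m+2=q+1$ by Serre's theorem \cite{Serre}.

\begin{prop}\label{norms}
For every algebraic extension $L/F$ there are isomorphisms
$$KH_0(Z_\bullet/L)\cong H^{q+1}(L,\Lambda(q)),\qquad KH_1(Z_\bullet/L)\cong Q(Z/L),$$
compatible with algebraic extension of $L$.
\end{prop}

\begin{proof}
We write $Z$ for $Z_L$, and $Z_j$ for its $(j+1)$-fold product over $L$. For a
separated morphism $f\colon Y\to\Spec L$ of finite type, consider the \'etale homology
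$$h(Y)=R\Gamma(Y,f^!\Lambda(q))[q+1],\qquad h_i(Y)=H^{-i}(h(Y)).$$
It is covariant for proper maps and has localization triangles. If $Y$ is smooth of
pure dimension $a$, then $h_{a+b}(Y)=H^{a+q+1-b}(Y,\Lambda(a+q))$.

Let $h(Z_\bullet)$ be the geometric realization of $j\mapsto h(Z_j)$, formed with the
face maps only. We claim that $h(Z_\bullet)\to h(\Spec L)$ is an equivalence. If $f_j$
is the structure map of $Z_j$, then the map from the realization of
$j\mapsto f_{j*}f_j^!\Lambda$ to $\Lambda$ is an equivalence in the derived category of
Galois modules. Indeed, this can be checked over $\bar L$, where a rational point of
$Z$ gives an extra degeneracy. The claim follows because $R\Gamma(L,-)$ commutes with
colimits, $\mathrm{cd}(L)$ being finite.

Each $h(Z_j)$ has the niveau filtration, whose $a$-th step is the colimit of the
$h(Y)$ over the closed $Y\subset Z_j$ of dimension at most $a$. The face maps respect
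these filtrations. We filter $h(Z_\bullet)$ by the sum of the niveau and the simplicial
degree. This filtration is exhaustive and bounded below, and gives a spectral sequence
$$E^1_{r,b}=\bigoplus_{a+j=r}\ \bigoplus_{y\in(Z_j)_{(a)}}
H^{a+q+1-b}(\kappa(y),\Lambda(a+q))\ \Longrightarrow\ H^{q+1-r-b}(L,\Lambda(q)).$$
The differential $d^1$ is the total differential formed from the niveau differentials
and the alternating sums of the push-forwards along the face maps. By \cite{JSS} the
niveau differentials are those of Kato, up to signs which do not affect homology. Thus
$E^2_{r,0}=KH_r(Z_\bullet/L)$.

A point $y$ of dimension $a$ has $\mathrm{cd}(\kappa(y))\leq a+q+1$, so $E^1_{r,b}=0$
for $b<0$. We obtain the first isomorphism, and an exact sequence
$$\bigoplus_{z\in Z_{(0)}}H^q(\kappa(z),\Lambda(q))\to H^q(L,\Lambda(q))\to
KH_1(Z_\bullet/L)\to0,$$
in which the first map is the sum of the corestrictions. By the norm residue theorem
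\cite{Voe2}, its cokernel is $Q(Z/L)/n=Q(Z/L)$. Pull-back along an algebraic extension
of $L$ preserves dimensions of closed subsets, hence induces a map of spectral
sequences. This gives the compatibility.
\end{proof}

\subsection{The exact sequence}
For $U\subset X$ open with complement $T$, the group
$H^*_c(\cZ^{\an}_{U,\bullet},\Lambda)$ is the cohomology of the pair of simplicial
compact spaces $(\cZ^{\an}_\bullet,\cZ^{\an}_{T,\bullet})$. Two models of $Z$ agree over
a dense open set, so the groups $D_i(Z)$ do not depend on $X$ or $\cZ$.

\begin{thm}\label{sequence}
The map $\loc$ has image in the direct sum, and there is an exact sequence
$$\bigoplus_vKH_2(Z_\bullet/F_v)\to D_2(Z)\to Q(Z/F)\xrightarrow{\loc}
\bigoplus_vQ(Z/F_v)\to D_1(Z)\to0.$$
Moreover, $D_i(\Spec F)=0$ for $i\geq1$.
\end{thm}

\begin{proof}
Consider the complex
$$\mathcal W=\varinjlim_T\,W(\cZ_\bullet)/W(\cZ_{T,\bullet}),$$
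where $T$ runs over the proper closed subsets of $X$. By Proposition \ref{duality}, the
dual of $W(\cZ_\bullet)/W(\cZ_{T,\bullet})$ computes the groups
$H^*_c(\cZ^{\an}_{X\setminus T,\bullet},\Lambda)$. These are finite, because only
finitely many simplicial degrees contribute to each of them. Dualizing again and passing
to the colimit, we get
$$H_{m+i}(\mathcal W)\cong D_i(Z).$$

On the other hand, by \eqref{localization} only the points over the generic point of $X$
contribute to $\mathcal W$. Since $k_v/k$ is algebraic, these are the points of the
schemes $Z_j$ and $Z_j\otimes_FF_v$. A point of dimension $a$ in such a generic fiber has
dimension $a+m$ in the total space. Hence
\begin{equation}\label{cone}
\mathcal W\cong\cone\Big(C^q(Z_\bullet/F)\to
\bigoplus_vC^q(Z_{F_v,\bullet}/F_v)\Big)[m].
\end{equation}
We take the long exact homology sequence and apply Proposition \ref{norms}. The map on
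$KH_1$ is $\loc$, and the map on $KH_0$ is injective by Theorem \ref{jannsen}. This gives
the exact sequence.

For $Z=\Spec F$, the two complexes in \eqref{cone} have homology only in degree zero,
where the map is injective. This gives the last assertion.
\end{proof}

\section{Comparison to the theorem of Kato and Saito}

In this section, $E$ denotes a field which is complete for a non-archimedean, possibly
trivial, absolute value with residue characteristic zero. For an $E$-scheme, $(-)^{\an}$
refers to this absolute value. The completed residue fields $\cH(x)$ of the points
$x\in X^{\an}$ are such fields.

\subsection{Primary points}

\begin{defn}
Let $Y$ be a proper $E$-scheme. A point $z\in Y^{\an}$ is \emph{primary} if $E$ is
algebraically closed in $\cH(z)$.
\end{defn}

The image of a primary point under an $E$-morphism is primary. A finite extension of $E$
has degree equal to its ramification index times its residue degree. So we have the
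following criterion.

\begin{lem}\label{criterion}
Let $E'/E$ be an extension of complete valued fields. If $|E'^\times|/|E^\times|$ is
torsion free and the residue field of $E$ is algebraically closed in that of $E'$, then
$E$ is algebraically closed in $E'$. \qed
\end{lem}

\begin{lem}\label{acyclic}
If $Y$ has a primary point, then its \v Cech nerve over $E$ satisfies
$R\Gamma(Y^{\an}_\bullet,\Lambda)\simeq\Lambda$.
\end{lem}

\begin{proof}
Let $\mathbb E$ be the completed algebraic closure of $E$, and $G$ the absolute Galois
group. For every proper $E$-scheme $S$ we have $S^{\an}=S_{\mathbb E}^{\an}/G$
\cite[Cor.\ 1.3.6]{Ber}. If $z$ is primary, then $\cH(z)\otimes_EL$ is a field for every
finite extension $L/E$. Hence there is only one point $\bar z\in Y_{\mathbb E}^{\an}$ over
$z$, and it is fixed by $G$.

We use Poineau's theorem \cite[Cors.\ 3.7, 3.14]{Poi}: for $y\in S_{\mathbb E}^{\an}$ the
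tensor norm on $\cH(\bar z)\widehat\otimes_{\mathbb E}\cH(y)$ is multiplicative, and the
resulting map $S^{\an}_{\mathbb E}\to S^{\an}_{\cH(\bar z)}$ is continuous. Composing it
with the map $S^{\an}_{\cH(\bar z)}\to(Y\times S)^{\an}_{\mathbb E}$ defined by $\bar z$
gives a continuous section of the projection to $S_{\mathbb E}^{\an}$. This section is
$G$-equivariant because $\bar z$ is fixed. It is functorial in $S$ because the completed
tensor product over $\mathbb E$ preserves isometric embeddings. So it descends to
continuous sections
$$\sigma_S\colon S^{\an}\to(Y\times S)^{\an},$$
functorial in $S$.

Taking for $S$ the powers of $Y$, including $\Spec E$, we obtain maps
$\sigma\colon Y_{j}^{\an}\to Y_{j+1}^{\an}$ for $j\geq-1$ with $d_0\sigma=\mathrm{id}$ and
$d_{i+1}\sigma=\sigma d_i$. They contract the augmented complex
$j\mapsto H^t(Y_j^{\an},\Lambda)$ for every $t$. The spectral sequence of the simplicial
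space $Y_\bullet^{\an}$ now gives the result.
\end{proof}

Let $\pi\colon\cZ^{\an}_\bullet\to X^{\an}$ be the augmentation, and put
$$\cK=\cone(\Lambda\to R\pi_*\Lambda).$$
For $x\in X^{\an}$ we write $\cZ_x=\cZ\times_X\Spec\cH(x)$. The fiber of $\pi$ over $x$ is
the analytification of the \v Cech nerve of $\cZ_x$. By proper base change for compact
spaces and Lemma \ref{acyclic},
\begin{equation}\label{stalk}
\cK_x=0\quad\text{if $\cZ_x$ has a primary point.}
\end{equation}

\begin{prop}\label{vanishing}
Assume that there is a dense open $U\subset X$ such that $\cZ_x$ has a primary point for all
$x\in U^{\an}$. Then $D_i(Z)=0$ for $i\geq1$.
\end{prop}

\begin{proof}
By \eqref{stalk}, the map $H^*_c(V^{\an},\Lambda)\to H^*_c(\cZ^{\an}_{V,\bullet},\Lambda)$ is
an isomorphism for every open $V\subset U$. Hence $D_i(Z)\cong D_i(\Spec F)$, which vanishes
for $i\geq1$ by Theorem \ref{sequence}.
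\end{proof}

Note that $U^{\an}$ contains all real valuations of $F/k$, including those centered outside
$U$. So the hypothesis is a condition on all degenerations of $Z$.

\subsection{Existence of primary points}
Let $O$ be the valuation ring of $E$ and $\kappa$ its residue field.

\begin{lem}\label{split}
Let $\cY$ be a proper $O$-scheme. Assume that $\cY_\kappa$ has a geometrically irreducible
open subset along which $\cY$ is smooth over $O$. Then $\cY_E$ has a primary point.
\end{lem}

\begin{proof}
The local ring of $\cY$ at the generic point of this subset is essentially \'etale over the
Gauss valuation ring of a field $E(T_1,\dots,T_e)$. So it is a valuation ring with the same
value group as $O$, and $\kappa$ is algebraically closed in its residue field. It defines a
point of $\cY_E^{\an}$, which is primary by Lemma \ref{criterion}.
\end{proof}

We need the following case of \cite[Thm.\ 1.2]{HX}.

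\begin{thm}[Hogadi--Xu]\label{hx}
Let $\cY\to S$ be a dominant proper morphism of varieties over a field of characteristic zero,
with $S$ smooth and with rationally connected generic fiber. Then the fiber over every point
$s\in S$ contains a geometrically irreducible, rationally connected subvariety defined over
$\kappa(s)$.
\end{thm}

\begin{prop}\label{rc}
Every smooth, proper, rationally connected variety $Y$ over $E$ has a primary point.
\end{prop}

\begin{proof}
Let $E'$ be the completion of $E(T_r: r\in\R_{>0})$ for the Gauss norm with $|T_r|=r$. For
$L/E$ finite, $L\otimes_EE'$ is the corresponding completion of $L(T_r:r\in\R_{>0})$, hence a
field. So $E$ is algebraically closed in $E'$, and a primary point of $Y_{E'}$ maps to a
primary point of $Y$. We may therefore assume that $|E^\times|=\R_{>0}$.

By a model we mean an integral projective $O$-scheme $\cY$ with function field $E(Y)$. Let
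$P(\cY)$ be the set of points $y\in\cY_\kappa$ such that $\kappa$ is algebraically closed in
$\kappa(y)$.

We first show that $P(\cY)\neq\emptyset$. The scheme $\cY$ is flat and of finite type over a
valuation ring, hence of finite presentation. By Zariski's local uniformization \cite{Zar}, $O$
is a filtered union of smooth $\Q$-algebras. So $\cY$ is the base change of a projective scheme
$\cY_0$ over such a subalgebra $A\subset O$. The generic fiber of $\cY_0$ is geometrically
integral and rationally connected, since its base change to $E$ is integral and birational to
$Y$. We apply Theorem \ref{hx} to the closure of this generic fiber and to the image
$s\in\Spec A$ of the closed point of $\Spec O$. After base change from $\kappa(s)$ to $\kappa$,
we obtain a geometrically irreducible subvariety of $\cY_\kappa$. Its generic point lies in
$P(\cY)$.

Next, $P(\cY)$ is closed in the constructible topology of $\cY_\kappa$. Indeed, if $\kappa(y)$
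contains a finite extension $\kappa'\neq\kappa$ of $\kappa$, then so do the residue fields of all
points in a dense open subset of $\overline{\{y\}}$. Thus the sets $P(\cY)$ form a cofiltered
system of non-empty compact Hausdorff spaces, and we can choose a point of their limit. The union
of the corresponding local rings is a valuation ring $V$ of $E(Y)$ dominating $O$, and $\kappa$ is
algebraically closed in its residue field $\kappa_V$.

It remains to pass to a valuation of rank one. Choose $\varpi\in O$ with $0<|\varpi|<1$, and put
$\mathfrak p=\sqrt{\varpi V}$ and $\mathfrak q=\bigcap_i\varpi^iV$. Then
$V'=(V/\mathfrak q)_{\mathfrak p}$ is a valuation ring of rank one dominating $O$, whose residue
field is the fraction field of $V/\mathfrak p$. The valuation ring $V/\mathfrak p$ contains
$\kappa$, hence it contains the algebraic closure of $\kappa$ in its fraction field. This
algebraic closure embeds into $\kappa_V$, so it equals $\kappa$. By Lemma \ref{criterion}, $E$ is
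algebraically closed in the completion of $\operatorname{Frac}V'$.

Finally, $\operatorname{Frac}V'$ is the residue field of the valuation ring
$V_{\mathfrak q}\supset E$. Since $Y$ is proper, it has a point with values in
$\operatorname{Frac}V'$. The corresponding point of $Y^{\an}$ is primary.
\end{proof}

\subsection{The norm principle}
We say that a proper morphism $\cY\to X$ has \emph{split fibers} if the fiber over every point of
the scheme $X$ has a geometrically irreducible open subset along which the morphism is smooth.

\begin{thm}\label{HNP}
Assume that there is an $F$-morphism $Y\to Z$, where either
\begin{enumerate}
\item[(a)] $Y$ is smooth, proper and rationally connected, or
\item[(b)] $Y$ is the generic fiber of a proper morphism $\cY\to X$ with split fibers.
\end{enumerate}
Then $\loc\colon Q(Z/F)\to\bigoplus_vQ(Z/F_v)$ is an isomorphism. This applies in the three cases
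of Theorem \ref{introB}.
\end{thm}

\begin{proof}
The morphism $Y\to Z$ extends to a morphism $\cY_U\to\cZ_U$ of proper schemes over a dense open
$U\subset X$. In case (a) we may assume that $\cY_U\to U$ is smooth, and then all its fibers are
rationally connected \cite[IV.3.11]{Kol}. Let $x\in U^{\an}$. In case (a), $\cY_x$ has a primary
point by Proposition \ref{rc}. In case (b), the map $\Spec\cH(x)\to X$ extends to the valuation
ring of $\cH(x)$ because $X$ is proper, and Lemma \ref{split} applies to the pull-back of $\cY$.
So in both cases $\cY_x$, and hence $\cZ_x$, has a primary point. Proposition \ref{vanishing} gives
$D_1(Z)=D_2(Z)=0$, and we conclude by Theorem \ref{sequence}.

Case (1) of Theorem \ref{introB} falls under (a), and case (3) falls under (b) with
$\cY=Z_0\times_kX$. In case (2), $Z$ is a fiber of the universal family over the affine space over
$F$ of $r$-tuples of forms of degrees $d_1,\dots,d_r$. The total space of this family is a vector
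bundle over $\mathbb P^N_F$. Its generic fiber is a point or a smooth Fano variety, hence rationally
connected \cite[V.2.13]{Kol}. By Theorem \ref{hx}, $Z$ contains a rationally connected subvariety
defined over $F$, and a resolution of this subvariety satisfies (a).
\end{proof}

Recall from \cite{KK} that a field is $C_1^q$ if, for every finite extension $L$ and every
hypersurface of degree $d\leq N$ in $\mathbb P^N_L$, the norms from the closed points of the
hypersurface generate $K^M_q(L)$.

\begin{cor}\label{surj}
1) Let $Z$ be as in Theorem \ref{HNP}. If $Z$ has a zero-cycle of degree one over $F_v$ for every
finite place $v$, then $Q(Z/F)=0$.

2) If $F_v$ is $C_1^{m+1}$ for every finite place $v$, then $F$ is $C_1^{m+1}$.
\end{cor}

\begin{proof}
If $v$ is archimedean, then $F_v$ is a non-real function field in $m$ variables over a real closed
or algebraically closed field. Hence $\mathrm{cd}(F_v)\leq m$, so that $K^M_q(F_v)/n=0$ and
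$Q(Z/F_v)=0$. Now 1) follows from Theorem \ref{HNP} and the projection formula.

For 2), let $F'/F$ be finite with field of constants $k'$. For a place $w$ of $k'$ over $v$, the field
$F'_w$ is a finite extension of $F_v$. So the claim follows from case (2) of Theorem \ref{introB} for
$F'/k'$.
\end{proof}

\section{Function fields of curves}

Assume that $m=1$ and that $Z$ is smooth and geometrically connected. Choose a dense open
$U\subset X$ over which $\cZ$ is smooth with geometrically connected fibers. For a closed point
$x\in X$, let $\widehat Z_{x,\bullet}$ be the \v Cech nerve of $Z$ over the completion of $F$ at $x$,
which we endow with an $x$-adic absolute value.

\begin{thm}\label{curves}
For $i\geq1$ the group $D_i(Z)$ is finite, and
$$D_i(Z)\cong\bigoplus_{x\in X\setminus U}H^i(\widehat Z^{\an}_{x,\bullet},\Lambda)^\vee.$$
In particular, $\loc\colon Q(Z/F)\to\bigoplus_vQ(Z/F_v)$ has finite kernel and cokernel.
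\end{thm}

\begin{proof}
The space $X^{\an}$ consists of the trivial absolute value of $F$, the closed points $x$ of $X$, and
for each $x$ the open edge $R_x\cong\R_{>0}$ of $x$-adic absolute values. Let $R$ be the union of the
edges $R_x$ with $x\notin U$, and let $V\subset U$ be a dense open subset. Every point of
$V^{\an}\setminus R$ has its center in $U$. By Lemma \ref{split} and \eqref{stalk}, the stalks of
$\cK$ at these points vanish. Hence $H^*_c(R,\cK)\cong H^*_c(V^{\an},\cK)$.

For $j\geq2$ we have $H^j_c(R,\Lambda)=0$. We also have $H^j_c(V^{\an},\Lambda)=0$, because
$V^{\an}$ is the complement of a finite set in the contractible compact space $X^{\an}$. So extension
by zero gives isomorphisms
$$H^j_c(\pi^{-1}(R),\Lambda)\xrightarrow{\ \sim\ }H^j_c(\cZ^{\an}_{V,\bullet},\Lambda)
\qquad(j\geq2).$$
Thus the system defining $D_i(Z)$ is constant for $V\subset U$ and $i\geq1$, and its terms are finite
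by Proposition \ref{duality}. Raising seminorms to positive real powers identifies $\pi^{-1}(R_x)$
with $\R_{>0}\times\widehat Z^{\an}_{x,\bullet}$, and the K\"unneth formula gives the stated
isomorphism. The last assertion follows from Theorem \ref{sequence}.
\end{proof}

The degenerate fibers can indeed obstruct the norm principle.

\begin{thm}\label{counter}
Let $k=\Q(\sqrt{-1})$ and $F=k(t_1,\dots,t_m)$ with $m\geq1$. There are a torsor $Z$ under an abelian
surface over $F$ and an element $a\in k^\times$ such that the symbol $\{t_m,\dots,t_1,a\}$ vanishes in
$Q(Z/F_v)$ for all $v$, but not in $Q(Z/F)$.
\end{thm}

\begin{proof}
Let $k'=k(\sqrt{13},\sqrt{17})$. All decomposition groups of $\Q(\sqrt{13},\sqrt{17})/\Q$ are cyclic,
hence so are those of the biquadratic extension $k'/k$. By \cite[\S11.4]{Tate} there is an element
$a\in k^\times$ which is a norm from $k'\otimes_kk_v$ for all $v$, but is not a norm from $k'$.

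Put $t=t_1$, and let $A$ be the elliptic curve $y^2=x(x+1)(x+t)$ over $k(t)$. Its $2$-torsion is
rational, and it has split multiplicative reduction at $t=0$. Over $K=k((t))$ we thus have the Tate
uniformization $A(\bar K)=\bar K^\times/\tau^{\Z}$. Let $P\in A(k(t))$ be the $2$-torsion point
represented by a square root of $\tau$. For $c\in k^\times$, let $\chi_c$ be the associated character
with values in $\Z/2$, and let $Z_c$ be the $A$-torsor given by the cocycle $g\mapsto\chi_c(g)P$. It has
a point over $k(\sqrt c)(t)$.

The valuation, divided by that of $\tau$, is a Galois invariant homomorphism $A(\bar K)\to\Q/\Z$ which
sends $P$ to $1/2$. For $L/K$ finite, it maps the class of $Z_c$ to the restriction of $\chi_c$ in
$H^1(L,\Q/\Z)$. Hence $Z_c(L)\neq\emptyset$ implies $\sqrt c\in L$. So the $A\times A$-torsor
$Z=Z_{13}\times Z_{17}$ has the following two properties:
\begin{enumerate}
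\item[(i)] $Z$ has a point over $k'(t)$;
\item[(ii)] every finite extension of $k((t))$ over which $Z$ has a point contains $k'$.
\end{enumerate}
We also write $Z$ for its base change to $F$.

Write $a$ as the norm of $b_v\in(k'\otimes_kk_v)^\times$. By the projection formula,
$\{t_m,\dots,t_1,a\}$ is the norm of $\{t_m,\dots,t_1,b_v\}$ from $k'\otimes_kF_v$. By (i), $Z$ has a
point over each factor of this algebra. So the symbol vanishes in $Q(Z/F_v)$.

Suppose that it vanishes in $Q(Z/F)$. For a discrete valuation $u$ of $F$ and a finite extension $F'/F$,
residues and norms are related by
$$\partial_u\circ N_{F'/F}=\sum_{w\mid u}N_{\kappa(w)/\kappa(u)}\circ\partial_w.$$
If $m\geq2$, let $u$ be the $t_m$-adic valuation. Since $Z$ is proper and defined over $k(t)$, a point of
$Z$ over $F'$ gives a point over each $\kappa(w)$. Hence $\{t_{m-1},\dots,t_1,a\}$ is a sum of norms from
points of $Z$ over $k(t_1,\dots,t_{m-1})$. By induction we may assume that $m=1$.

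Now let $u$ be the $t$-adic valuation. If $Z(F')\neq\emptyset$, then every $\kappa(w)$ contains $k'$ by
(ii). The formula shows that $a=\partial_u\{t,a\}$ is a norm from $k'$, which is a contradiction.
\end{proof}

\end{document}
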